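\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathpazo}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Enc}{\mathrm{Enc}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rej}{rej}

\title{Local Correction and Testing of Explicit $\eps$-balanced Codes\\
Near the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

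\begin{document}
\maketitle

Ta-Shma [STOC 2017] constructed explicit binary codes of distance
$1/2-\eps/2$ and rate $\eps^{2+o(1)}$, close to the Gilbert--Varshamov
bound, and Jeronimo, Quintana, Srivastava and Tulsiani [FOCS 2020]
decoded them in polynomial time. Codes of such a rate that can be
corrected or tested by reading a few positions were known only through
random constructions. The explicit ones had rate about $\eps^3$.

We prove the following for $\eps$-balanced binary linear codes of block
length $N$:
\begin{itemize}
\item There are explicit codes of rate $\eps^{2+o(1)}$ that are locally
  correctable from a $1/4-o(1)$ fraction of errors with $N^{o(1)}$
  queries.
\item There are explicit codes of rate $\eps^{2+o(1)}$ that are locally
  testable with three queries, and whose soundness is an absolute
  constant, independent of $\eps$.
\item With four queries, and a randomized construction, the rate can be
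  raised to $1-o(1)$ times the Gilbert--Varshamov rate.
\end{itemize}

Ta-Shma's analysis bounds an operator norm, so his codes stay balanced
when a second code is added at the first vertex of every walk. We use
this to superimpose a code that can be read locally. For testing, we
append a short certificate and strengthen it with a linear version of
Dinur's gap amplification.

\section{Introduction}

The Gilbert--Varshamov (GV) bound \cite{Gil52,Var57} gives binary codes
of distance $1/2-\eps/2$ and rate $\Omega(\eps^2)$, but no efficient way
to write one down. Ta-Shma \cite{Ta17} came within a factor
$\eps^{o(1)}$ of this rate with an explicit construction. His codes are
$\eps$-balanced: every nonzero codeword has relative weight between
$1/2-\eps/2$ and $1/2+\eps/2$. Cohen and Cohen \cite{CC26} have since
reduced the $o(1)$ term, and Hsieh, Mohanty and Zhang \cite{HMZ26} have
found a simpler construction.

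Decoding came later. Jeronimo, Quintana, Srivastava and Tulsiani
\cite{JQST20}, building on \cite{AJQST20}, gave a polynomial-time unique
decoder for a variant of Ta-Shma's codes. Near-linear time
\cite{JST21,BD22} and list decoding up to the Johnson bound \cite{RR23}
followed. All of these algorithms read the whole received word. Codes
near the GV bound with \emph{local} algorithms do exist, as Gopi et al.\
\cite{GKORS17} showed, but they are random, and no efficient way to
verify their distance is known. This suggests the following question:
\begin{center}
\emph{Can explicit binary codes near the GV bound be corrected and tested
locally?}
\end{center}

We show that they can. Throughout,
$\beta=\beta(\eps)=(\log_2(1/\eps))^{-1/5}$, which tends to $0$ with
$\eps$.

\begin{theorem}[Local Correction]\label{thm:lcc}
For every sufficiently small $\eps>0$ and every $\gamma\in(0,1/8)$, there
are explicit linear codes $\Cc\subseteq\F_2^N$, for infinitely many $N$,
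that
\begin{enumerate}[(i)]
\item are $\eps$-balanced,
\item have rate $\gamma^{O(1)}\cdot\eps^{2+O(\beta)}$, and
\item are locally correctable from a $1/4-\gamma$ fraction of errors with
  $\poly(1/(\eps\gamma))\cdot 2^{O(\sqrt{\log N\log\log N})}$ queries.
\end{enumerate}
\end{theorem}

For $\gamma=\eps^{\beta}$ the rate is $\eps^{2+o(1)}$, and the radius is
a $1-o(1)$ fraction of half the minimum distance.

\begin{theorem}[Local Testing]\label{thm:ltc}
There is an absolute constant $\kappa>0$ such that, for every
sufficiently small $\eps>0$, there are explicit linear codes
$\Cc\subseteq\F_2^N$, for infinitely many $N$, that
\begin{enumerate}[(i)]
\item are $\eps$-balanced,
\item have rate $\eps^{2+O(\beta)}$, and
\item are locally testable with $3$ queries and soundness $\kappa$.
\end{enumerate}
\end{theorem}

Neither the number of queries nor the soundness depends on $\eps$. In
this respect the codes behave like the Hadamard code under the linearity
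test \cite{BLR93}, although their length is linear in their dimension.
If explicitness is dropped, one more query reaches the GV bound together
with its leading constant.

\begin{theorem}[Local Testing at the GV Bound]\label{thm:gv}
There is an absolute constant $\kappa>0$ such that, for every
sufficiently small $\eps>0$ and infinitely many $N$, there are
$\eps$-balanced linear codes $\Cc\subseteq\F_2^N$ of rate
$(1-O(\eps^{1/10}))\cdot\eps^2/(2\ln2)$ that are locally testable with
$4$ queries and soundness $\kappa$.
\end{theorem}

We fall short of the two central problems of the area. We do not remove
the $o(1)$ from Ta-Shma's exponent, and we do not reach list decoding
radius $1/2-\eps$ at rate $\eps^{2+o(1)}$, as asked in \cite{JQST20}. Our
theorems add locality to a known trade-off between rate and distance.
They also have limitations of their own. The correctable and the testable
codes are different families. The testers spend a constant fraction of
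their queries on at most an $\eps$ fraction of the positions, so they may
reject words that are very close to the code. The constant $\kappa$ is
tiny.

\medskip
\noindent\textbf{Local codes of high distance.}\enspace
Kopparty, Meir, Ron-Zewi and Saraf \cite{KMRS17} built explicit locally
correctable codes (LCCs) and locally testable codes (LTCs) of constant
rate with subpolynomial query complexity. Their binary codes attain the
Zyablov bound, which gives rate about $\eps^3$ in our regime. Gopi et
al.\ \cite{GKORS17} reached the GV bound by concatenating with
independent random inner codes, following Thommesen \cite{Tho83}; see
also \cite{HRW17}. Dinur et al.\ \cite{DELLM22} and Panteleev and
Kalachev \cite{PK22} constructed good LTCs with constantly many queries.
These can serve as the starting point of the random concatenation, with
a query complexity that depends on the target parameters.
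Table~\ref{tab} compares the results.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Reference} & \textbf{Rate} & \textbf{Explicit} & \textbf{Algorithm}\\
\hline
\cite{KMRS17} & about $\eps^3$ & yes & LCC, LTC\\
\cite{GKORS17} & near GV & no & LCC, LTC\\
\cite{Ta17,JQST20} & $\eps^{2+o(1)}$ & yes & global decoding\\
\hline
Theorem~\ref{thm:lcc} & $\eps^{2+o(1)}$ & yes & LCC\\
Theorem~\ref{thm:ltc} & $\eps^{2+o(1)}$ & yes & 3-query LTC\\
Theorem~\ref{thm:gv} & $(1-o(1))\cdot$GV & no & 4-query LTC\\
\hline
\end{tabular}
\caption{Binary codes of distance $1/2-\eps/2$.}\label{tab}
\end{table}

\noindent\textbf{Sources of the techniques.}\enspace
All our bounds on bias rest on Ta-Shma's theorem. The code that we
superimpose is the expander bundling of Alon et al.\ \cite{ABNNR92}, and
its soft decoding rule is in the spirit of Forney \cite{For66}. The
amplification lemma of Section~\ref{sec:amp} adapts Dinur's gap
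amplification \cite{Din07}, using walks of random length as in
Radhakrishnan's version \cite{Rad06}. Meir \cite{Mei09} and Viderman
\cite{Vid13} already applied gap amplification to LTCs, and already gave
auxiliary positions a small weight. We prove the lemma in full because we
need a particular form of it.

\section{Preliminaries and Notation}

\subsection{Codes}

We write $\Delta(f,g)$ for relative Hamming distance and
$\bias(z)=|\E_i(-1)^{z_i}|$. A linear code is \emph{$\eps$-balanced} if
its nonzero words have bias at most $\eps$. A family is \emph{explicit}
if, for fixed $\eps$ and $\gamma$, a generator matrix (and the list of
tests, for an LTC) can be computed deterministically in time $\poly(N)$.
Constants hidden by $O(\cdot)$ are absolute.

\begin{definition}[LCC]
A code $\Cc$ is \emph{locally correctable from a $\rho$ fraction of errors
with $Q$ queries} if some randomized algorithm, given $i$ and oracle
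access to a word within distance $\rho$ of $c\in\Cc$, makes at most $Q$
queries and outputs $c_i$ with probability at least $2/3$.
\end{definition}

\begin{definition}[LTC]
A linear code $\Cc$ is \emph{locally testable with $Q$ queries and
soundness $\kappa$} if there is a distribution on parity checks of $\Cc$
of weight at most $Q$ such that every word $f$ violates a random check
with probability at least $\kappa\cdot\Delta(f,\Cc)$.
\end{definition}

\subsection{Known Ingredients}

A \emph{$\lambda$-expander} is a regular undirected multigraph whose
normalized adjacency matrix has norm at most $\lambda$ on the vectors
orthogonal to $\mathbf 1$.

\begin{fact}[see \cite{Vad12}]\label{fact:exp}
For every $\lambda\in(0,1)$ there is a degree $\poly(1/\lambda)$ for which
a $\lambda$-expander on any given number $n$ of vertices can be built in
time $\poly(n,1/\lambda)$.
\end{fact}

\begin{fact}[\cite{AGHP92}]\label{fact:aghp}
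For all $D$ and $\gamma$ there is an explicit linear map
$E:\F_2^D\to\F_2^J$, with $J=O(D^2/\gamma^2)$, such that
$\bias(E(a))\le\gamma$ for all $a\neq0$.
\end{fact}

\begin{fact}[\cite{BLR93,BCHKS96}]\label{fact:blr}
Let $y$ be an $\F_2$-valued function on a finite $\F_2$-vector space.
Then $\Pr_{\phi,\psi}[y(\phi)+y(\psi)\neq y(\phi+\psi)]$ is at least the
distance from $y$ to the nearest linear function.
\end{fact}

We start from two families of base codes. In both, $r_0$, $\delta_0$,
$\rho_0$, $\kappa_0$ and $q_0$ are positive absolute constants.

\begin{fact}[\cite{KMRS17}]\label{fact:lcc}
For infinitely many $m$ there is an explicit $(1-\delta_0)$-balanced
linear code $L\subseteq\F_2^m$ of rate at least $r_0$ that is locally
correctable from a $\rho_0$ fraction of errors with
$2^{O(\sqrt{\log m\log\log m})}$ queries.
\end{fact}

\begin{fact}[\cite{DELLM22,PK22}]\label{fact:ltc}
For infinitely many $m$ there is an explicit $(1-\delta_0)$-balanced
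linear code $L\subseteq\F_2^m$ of rate at least $r_0$, with a list of
parity checks, such that each check has weight at most $q_0$, each
position is in at least one and at most $q_0$ checks, and every $f$
violates at least $\kappa_0\cdot m\cdot\Delta(f,L)$ checks.
\end{fact}

The cited papers state a lower bound on the distance. To bound the bias,
double the length by appending zeros, and add a check of weight one for
each new position. This changes only the constants.

\section{Proof Overview}

Ta-Shma's code has one position for every walk of length $t$ in a graph
of degree $d$. Each edge carries a sum of a few bits of a base codeword,
and a walk carries the sum over its edges. The bias is about $d^{-t/2}$,
while the length exceeds that of the base code by a factor of about
$d^t$.

\paragraph{Superimposing a readable code.}
The bound on the bias has the form
$\langle\mathbf 1,A^t\mathbf 1\rangle\le\|A\|^t$. It remains true if the
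first $\mathbf 1$ is replaced by any sign vector. So we may repeat each
walk $J$ times and add to the copies any $J$ bits that depend on the
first vertex. We add a short encoding of a bundle of base bits. The $J$
copies then form a word of a small code, up to one unknown sign, which is
the bit carried by the walk. The decoder ignores that sign and never has
to decode a direct sum. It recovers most base bits with a constant number
of queries each, and the corrector of the base code does the rest.

\paragraph{A short certificate.}
There are far fewer walks of length $t/2$ than walks of length $t$. In
fact they are less than an $\eps$ fraction, so we can append their bits
to the codeword at almost no cost in bias. A position is the sum of its
two halves, which is a three-query check. It remains to test the halves.
Each is a sum of $h=\poly\log(1/\eps)$ bits of a base LTC, and checking
the partial sums one by one gives soundness only $\Omega(1/h)$.

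\paragraph{Removing the dependence on $\eps$.}
A round of gap amplification doubles the soundness and multiplies the
size by a constant. After $O(\log h)$ rounds the soundness is an absolute
constant. The certificate has grown by a factor $\poly(h)$, which we can
still afford. The new variables become positions of the code, so they
must be linear functions of the message, and errors in them must be
detected too. We therefore track two distances through the rounds.

\section{Ta-Shma's Construction: What We Use}

\begin{definition}[Labeled Graph]
A \emph{labeled graph over $[m]$} is a directed multigraph $X$ on a set
$V$, with all in-degrees and out-degrees equal to $d$, in which each edge
$e$ has a list $\tau(e)\in[m]^{h_0}$. It is \emph{even} if each $i\in[m]$
makes up at most a $2/m$ fraction of all list entries.
\end{definition}

For $c\in\F_2^m$ let $e(c)=\sum_{i\in\tau(e)}c_i$. For a walk $w$, let
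$w(c)$ be the sum of $e(c)$ over its edges and let $w_0$ be its first
vertex. Let $W_t$ be the set of the $|V|d^t$ walks with $t$ edges. Define
$(A_c)_{u,v}=\frac1d\sum_{e:u\to v}(-1)^{e(c)}$.

\begin{fact}[\cite{Ta17}]\label{fact:tashma}
For every $\beta\in(0,1/10)$ there are $d\ge2$, $M$, $\eps_0>0$ and
$h_0=O(1/\beta)$, with $d,M,1/\eps_0\le2^{O(\beta^{-4})}$, such that the
following holds. For all large $n$ one can build in time $\poly(n)$ an
even labeled graph over $[n]$ of degree $d$, with $n\le|V|\le Mn$, for
which $\|A_z\|\le d^{-1/2+\beta}$ whenever $\bias(z)\le\eps_0$.
\end{fact}

This is \cite[Theorem 24]{Ta17}, as quoted in \cite[Section 4.3]{JQST20},
with the parameters of \cite[Section 8.1]{JQST20}. Take a power of two
$s\ge\max\{128,2/\beta\}$ with $s=O(1/\beta)$. The inner graph has degree
$d_2=s^{4s^2}$, has $d_2^{4s}$ vertices, and is a $\lambda_2$-expander for
$\lambda_2\le s^4/\sqrt{d_2}$. The base bias is $\eps_0=d_2^{-2}$. An edge
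of $X$ consists of $s$ steps of the $s$-wide replacement product, and is
labeled by the $s$ outer vertices that it visits. So $d=d_2^s$, and the
theorem gives $\|A_z\|\le3s^2\lambda_2^{s-3}\le d^{-1/2+2/s}$. The outer
graph has slightly fewer than $n$ or $2n$ vertices, and $z$ is duplicated
if necessary and truncated to fit. Each visited vertex is uniformly
distributed, so $X$ is even.

\begin{lemma}[Walk Codes]\label{lem:walk}
For every sufficiently small $\eps$ and all large $m$ there is an explicit
even labeled graph over $[m]$ with $2\le d\le\eps^{-O(\beta)}$,
$m\le|V|\le\eps^{-O(\beta)}m$ and $h_0=O(\log(1/\eps))$, such that
\[
\Bigl|\E_{w\in W_t}\varphi(w_0)(-1)^{w(c)}\Bigr|\le d^{-(1/2-\beta)t}
\]
for all $t$, all $\varphi:V\to\{\pm1\}$ and all $c$ with
$\bias(c)\le1-\delta_0$.
\end{lemma}

\begin{proof}
Note that $2^{\beta^{-4}}=\eps^{-\beta}$. Take a $(\delta_0/4)$-expander of
constant degree on $[m]$, and let $z\in\F_2^n$ list the sums of $c$ along
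all its walks with $k$ vertices. By the bound for expander walks in
\cite{Ta17} (see \cite[Section 3]{JQST20}),
$\bias(z)\le(1-\delta_0/2)^{\lfloor(k-1)/2\rfloor}$. This is at most
$\eps_0$ for some $k=O(\beta^{-4})$, and then $n\le\eps^{-O(\beta)}m$.

In the graph of Fact~\ref{fact:tashma}, replace each label entry by the
$k$ vertices of the corresponding walk. The lists now have length
$O(\beta^{-5})=O(\log(1/\eps))$. The graph is still even, because each
vertex of a random walk is uniform. Finally, the expectation in the
statement is $\langle\varphi,A_c^t\mathbf 1\rangle$ in the normalized
inner product, which is at most $\|A_c\|^t$ in absolute value.
\end{proof}

\section{Local Correction of Explicit Codes}

\subsection{The Construction}

Let $L\subseteq\F_2^m$ be the code of Fact~\ref{fact:lcc}. Let $X$ consist
of $\lceil1/\gamma\rceil$ disjoint copies of the graph of
Lemma~\ref{lem:walk}; the bound of that lemma still holds. Let $t$ be
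least with $d^{-(1/2-\beta)t}\le\eps$, so that $d^t\le\eps^{-2-O(\beta)}$.
We need three more objects.
\begin{itemize}
\item A $\lambda$-expander on $[m]$ with $\lambda=\gamma\sqrt{\rho_0}/2$
  and degree $D=\poly(1/\gamma)$. Write $u[r]$ for the $r$th neighbor of
  $u$. The \emph{bundle} of $u$ is $a_u(c)=(c_{u[1]},\dots,c_{u[D]})$.
\item The map $E:\F_2^D\to\F_2^J$ of Fact~\ref{fact:aghp}, with bias
  $\gamma$.
\item A map $\pi:V\to[m]$ whose fibers all have size $q$ or $q+1$, where
  $q=\lfloor|V|/m\rfloor\ge1/\gamma$.
\end{itemize}
The positions of the code are the pairs $(w,j)\in W_t\times[J]$, and
$c\in L$ is encoded by
\[
\Enc(c)_{w,j}=w(c)+E\bigl(a_{\pi(w_0)}(c)\bigr)_j.
\]

\subsection{Decoding Most Base Bits}

\begin{lemma}[Approximate Local Decoding]\label{lem:approx}
There is a map $f\mapsto g\in\F_2^m$, in which each $g_i$ depends on
$\poly(1/(\eps\gamma))$ positions of $f$, such that
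$\Delta(f,\Enc(c))\le1/4-\gamma$ implies $\Delta(g,c)\le\rho_0$.
\end{lemma}

\begin{proof}
For a walk $w$, an index $r\in[D]$ and a bit $b$, define the score
\[
S_{w,r}(b)=\max_{a\in\F_2^D:\ a_r=b}\ \Bigl|\E_{j}(-1)^{f(w,j)+E(a)_j}\Bigr|.
\]
There are $D$ pairs $(u,r)$ with $u[r]=i$. Choose one uniformly, and then
a uniform $w$ with $\pi(w_0)=u$. Let $g_i$ be a bit $b$ maximizing
$\E S_{w,r}(b)$. It depends on at most $D(q+1)d^tJ$ positions.

Let $\theta_w=\E_j(-1)^{f(w,j)+\Enc(c)_{w,j}}$. The bit $w(c)$ does not
depend on $j$, so the true bundle $a^*$ has correlation exactly
$|\theta_w|$ in absolute value. Hence $S_{w,r}(c_i)\ge|\theta_w|$. For
$a\ne a^*$, the sum of the absolute correlations of $a$ and $a^*$ is at
most
\[
\max_{\pm}\ \E_j\bigl|(-1)^{E(a)_j}\pm(-1)^{E(a^*)_j}\bigr|
=1+\bias(E(a+a^*))\le1+\gamma .
\]
Therefore
\begin{equation}\label{eq:gap}
S_{w,r}(c_i)-S_{w,r}(c_i+1)\ \ge\ 2\theta_w-1-\gamma .
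\end{equation}

Let $\bar\theta_u$ be the average of $\theta_w$ over the walks with
$\pi(w_0)=u$. The fibers of $\pi$ differ in size by a factor at most
$1+\gamma$. So the fraction of errors above a uniform $u$ has expectation
at most $(1+\gamma)(1/4-\gamma)\le1/4-3\gamma/4$, and
$\E_u\bar\theta_u\ge1/2+3\gamma/2$. For uniform $i$, the average of
$\bar\theta$ over the neighbors of $i$ has the same mean, and has variance
at most $\lambda^2$. By Chebyshev's inequality it is at least
$1/2+\gamma$ for all but a $4\lambda^2/\gamma^2=\rho_0$ fraction of the
$i$. For each such $i$, the expectation of \eqref{eq:gap} is at least
$\gamma>0$, so $g_i=c_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lcc}]
The map $\Enc$ is linear. For $c\neq0$ and fixed $j$, apply
Lemma~\ref{lem:walk} with $\varphi(v)=(-1)^{E(a_{\pi(v)}(c))_j}$.
Averaging over $j$ gives $\bias(\Enc(c))\le\eps$. In particular $\Enc$ is
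injective. The length is
$N=|V|d^tJ\le m\cdot\gamma^{-O(1)}\eps^{-2-O(\beta)}$, which gives the
rate.

Each position of $\Enc(c)$ is a sum of at most $H=th_0+D$ bits of $c$. To
recover it, run the corrector of $L$ on the word $g$ of
Lemma~\ref{lem:approx}, $O(\log H)$ times for each of these bits, and take
majorities. All $H$ answers are correct with probability at least $2/3$.
Each query to $g$ costs $\poly(1/(\eps\gamma))$ queries to $f$.
\end{proof}

\begin{remark}
If $L$ is an expander code \cite{SS96} instead, Lemma~\ref{lem:approx}
gives a global decoder for radius $1/4-\gamma$ with running time
$O_{\eps,\gamma}(N)$. It uses no semidefinite programming.
\end{remark}

\section{Amplifying the Soundness of Linear Systems}\label{sec:amp}

A \emph{system} $S$ is a multiset of \emph{constraints}. Each constraint
lists at most three variables and asserts that their sum in $\F_2$ is
zero. The variables of $S$ are those that occur in it, and $|S|$ is the
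number of constraints. For assignments $f$ and $g$, let $\rej_S(f)$ be the
fraction of constraints violated by $f$. Let $d_S(f,g)$ be the fraction
of constraints that contain a variable on which $f$ and $g$ differ. For a
set $U$ of variables, let $\Delta_U(f,g)$ be the fraction of $U$ on which
they differ.

\begin{definition}[Soundness]
The pair $(S,U)$ is \emph{$(K,\eta)$-sound} if for every assignment $f$
there is a solution $x$ with
$\Delta_U(f,x)+\eta\cdot d_S(f,x)\le K\cdot\rej_S(f)$.
\end{definition}

\begin{lemma}[Amplification]\label{lem:amp}
There is an absolute constant $A$ with the following property. Let
$(S,U)$ be $(K,\eta)$-sound, with $\eta\le1$ and
$|S|\ge\max\{|U|,2^{31}\}$, and put $\omega=|S|/|U|$. One can build in
polynomial time a system $S'$, whose variables include those of $S$, such
that
\begin{enumerate}[(i)]
\item $|S|\le|S'|\le A|S|$,
\item restriction is a bijection from the solutions of $S'$ to those of
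  $S$, and
\item $(S',U)$ is $(K/2+A,\ \eta/(A\omega))$-sound.
\end{enumerate}
\end{lemma}

\subsection{The New System}

Let $S_v$ be the multiset of constraints containing the variable $v$. We
define a graph $G$ whose vertices are the constraints. Put a
$(1/2)$-expander of constant degree $D_1$ on each $S_v$, add loops to
make every degree $3D_1$, and add one more such expander on all of $S$.
Then $G$ is a $(7/8)$-expander of degree $4D_1$.

Let $R=2^{31}$, and let $B(a)$ be the ball of radius $R$ around the vertex
$a$. Let $Z_a$ be the set of variables occurring in $B(a)$. Let $Y_a$ be
the space of assignments to $Z_a$ that satisfy every constraint in $B(a)$.
A subset $\phi\subseteq Z_a$ defines the functional
$\alpha\mapsto\sum_{v\in\phi}\alpha_v$ on $Y_a$, which we also call
$\phi$. For each $a$ we introduce a \emph{table} of variables
$y_{a,\psi}$, one for each $\psi$ in the dual space $Y_a^*$.

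The system $S'$ has three families of constraints.
\begin{enumerate}
\item \emph{Linearity.} Choose $a$ and $\phi,\psi\in Y_a^*$ uniformly. The
  constraint is $y_{a,\phi}+y_{a,\psi}+y_{a,\phi+\psi}=0$.
\item \emph{Agreement.} Choose $\ell\in[2R+1]$ uniformly, and a uniform
  walk of $\ell$ steps in $G$, from $a$ to $b$. Choose a subset
  $\phi\subseteq Z_a\cap Z_b$, an endpoint $e\in\{a,b\}$ and
  $\psi\in Y_e^*$, all uniformly. The constraint is
  $y_{e,\psi}+y_{e,\psi+\phi}+u_{a,b,\phi}=0$, where $u_{a,b,\phi}$ is a
  new \emph{helper} variable.
\item \emph{Comparison.} For each variable $v$ and each $c\in S_v$, the
  \emph{group} of $(v,c)$ contains, for every $a\in B(c)$, all linearity
  constraints of $a$ and all constraints
  $y_{a,\psi}+y_{a,\psi+\{v\}}+v=0$. The group is included $m(v,c)$ times,
  where $m(v,c)=\lceil\omega/|S_v|\rceil$ if $v\in U$, and $m(v,c)=1$
  otherwise.
\end{enumerate}
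Balls, tables and groups have bounded size. So the first two distributions
are uniform on multisets of size $O(|S|)$. Also $\sum m(v,c)\le4|S|$ and
$m(v,c)\le2\omega$. We repeat each family so that all three have sizes
within a factor two of one another. Each then makes up at least a sixth
of $S'$, and (i) holds.

In a solution of $S'$, the table of $a$ is evaluation at some element of
$Y_a$. By the comparison constraints, this element agrees with the old
variables. So the old variables solve $S$ and determine the tables and
helpers. Conversely every solution of $S$ extends in this way. This
proves (ii).

\subsection{Analysis}

Fix an assignment $f$ to the variables of $S'$ and let $r=\rej_{S'}(f)$.
The fractions $r_1,r_2,r_3$ of violated constraints in the three families
are each at most $6r$. We decode $f$ in three steps.
\begin{itemize}
\item Let $\alpha_a\in Y_a$ give a linear function nearest to the table of
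  $a$.
\item For a constraint $c$, choose $j\in[R]$ uniformly and walk $j$ steps
  from $c$ to a vertex $a$. Let $\sigma(c)$ be a most likely value of the
  restriction $\alpha_a|_c$. It satisfies $c$. A constraint has at most
  four satisfying assignments, so this value has probability at least
  $1/4$.
\item Let $g(v)$ be a majority value of $\sigma(c)_v$ over $c\in S_v$.
\end{itemize}

\begin{claim}\label{clm:1}
If $r<2^{-26}$, then $\rej_S(g)\le r/2$.
\end{claim}

\begin{proof}
Call an oriented edge $(c,c')$ of $G$ \emph{faulty} if $\sigma(c)$ and
$\sigma(c')$ differ on a common variable. Let $\rho$ be the fraction of
faulty edges. The set $M_v=\{c\in S_v:\sigma(c)_v\ne g(v)\}$ is at most
half of $S_v$. So at least $D_1|M_v|/4$ edges of the expander on $S_v$
leave it, and they are all faulty. Every constraint violated by $g$ lies
in some $M_v$. Hence
\begin{equation}\label{eq:rho}
\rej_S(g)\le16\rho .
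\end{equation}

Let $p$ be the probability that $\alpha_a$ and $\alpha_b$ differ on
$Z_a\cap Z_b$, for the endpoints $a,b$ of the walk in the agreement
family. When they differ, the helper disagrees with $\phi(\alpha_e)$ with
probability at least $1/4$. The constraint is then violated unless one of
its two table entries disagrees with $\alpha_e$. Each entry is a uniform
entry of a uniform table, so by Fact~\ref{fact:blr} it disagrees with
probability at most $r_1$. Thus $r_2\ge p/4-2r_1$, and
\begin{equation}\label{eq:pupper}
p\le72r .
\end{equation}

We now bound $p$ from below. If $\rho\le1/R$, let $F$ be the set of faulty
edges. Otherwise let $F$ be a set of faulty edges of density between
$1/(2R)$ and $1/R$. Write $\rho'$ for the density of $F$. Let $T$ count
the steps $(c,c')\in F$ of the walk that are preceded by between $1$ and
$R$ steps, are followed by between $1$ and $R$ steps, and satisfy
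$\alpha_a|_c=\sigma(c)$ and $\alpha_b|_{c'}=\sigma(c')$. If $T>0$, then
$\alpha_a$ and $\alpha_b$ differ on a common variable, so $p\ge\Pr[T>0]$.

Fix $j,j'\in[R]$. Given that $\ell=j+j'+1$ and that step $j+1$ is
$(c,c')$, the endpoints are the ends of independent walks of $j$ and $j'$
steps from $c$ and $c'$. Summing over $j$ and $j'$,
\[
\E T\ \ge\ \frac{\rho'}{2R+1}\Bigl(\frac R4\Bigr)^2\ \ge\ \frac{R\rho'}{48}.
\]
Given that one step of a random walk is in $F$, the step $k$ places later
is in $F$ with probability at most $\rho'+(7/8)^{k-1}$. Indeed, let $\xi$
be the distribution of the head of a random edge of $F$, and let
$\zeta(c)$ be the fraction of edges out of $c$ that lie in $F$. Then
$\|\xi\|_2^2\le4D_1/|F|$ and $\|\zeta\|_2^2\le|F|/(4D_1)$, and the bound
follows from the expansion of $G$. Now $T$ is at most the number of steps
in $F$ when the walk is extended to $2R+1$ steps. Since $R\rho'\le1$,
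\[
\E T^2\le(2R+1)\rho'\,(1+4R\rho'+16)\le63R\rho'.
\]
Therefore $p\ge(\E T)^2/\E T^2\ge2^{-18}R\rho'\ge2^{-19}\min\{R\rho,1\}$.

Together with \eqref{eq:pupper}, this gives
$\min\{R\rho,1\}\le2^{26}r<1$. By \eqref{eq:rho},
$\rej_S(g)\le2^{30}r/R=r/2$.
\end{proof}

In the remaining estimates the hidden constants depend on $R$, which is
itself an absolute constant. Call a pair $(v,c)$ \emph{dirty} if $f$
violates some constraint of its group. Then
\begin{equation}\label{eq:dirty}
\sum_{(v,c)\text{ dirty}}m(v,c)=O(r|S|).
\end{equation}
If $(v,c)$ is not dirty, then every $a\in B(c)$ has an exactly linear
table, with $\alpha_a(v)=f(v)$. In particular $\sigma(c)_v=f(v)$.

\begin{claim}\label{clm:2}
We have $\Delta_U(f,g)=O(r)$ and $d_S(f,g)=O(r)$.
\end{claim}

\begin{proof}
If $f(v)\ne g(v)$, then $(v,c)$ is dirty for at least half of the
$c\in S_v$. These pairs contribute at least $|S_v|/2$ to
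\eqref{eq:dirty}, which bounds $d_S(f,g)$. If $v\in U$, they contribute at
least $\omega/2=|S|/(2|U|)$, which bounds $\Delta_U(f,g)$.
\end{proof}

\begin{claim}\label{clm:3}
Let $x$ be a solution of $S$ and $x'$ its extension to $S'$. Then
$d_{S'}(f,x')=O(\omega)\cdot(r+d_S(f,x))$.
\end{claim}

\begin{proof}
Call $c\in S$ \emph{bad} if it belongs to a dirty pair or contains a
variable on which $f\ne x$. By \eqref{eq:dirty}, the fraction of bad
constraints is $\nu=O(r)+d_S(f,x)$. If $B(a)$ contains no bad constraint,
then the table of $a$ is linear with $\alpha_a=x|_{Z_a}$, so it agrees
with $x'$. Hence an $O(\nu)$ fraction of the tables are wrong.

It follows that an $O(\nu)$ fraction of the linearity constraints contain
a wrong variable. An agreement constraint with a correct table and a
wrong helper is violated, so for that family the fraction is
$O(\nu)+r_2$. The group of $(v,c)$ contains a wrong variable only if $c$
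is within distance $2R$ of a bad constraint. There are $O(\nu|S|)$ such
groups, each included at most $2\omega$ times, so for the comparison
family the fraction is $O(\omega\nu)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:amp}]
Only (iii) remains. If $r\ge2^{-26}$, the zero solution works as long as
$A\ge2^{27}$. Otherwise, the soundness of $S$ and Claim~\ref{clm:1} give
a solution $x$ with $\Delta_U(g,x)+\eta\,d_S(g,x)\le Kr/2$. By
Claims~\ref{clm:2} and~\ref{clm:3}, for large enough $A$,
\[
\Delta_U(f,x')+\frac{\eta}{A\omega}\,d_{S'}(f,x')
\le O(r)+\Delta_U(g,x)+\eta\,d_S(g,x)\le(A+K/2)\,r .\qedhere
\]
\end{proof}

\subsection{A Certificate for Many Sums}

Let $L\subseteq\F_2^m$ be the code of Fact~\ref{fact:ltc}, with $m$ large.
A \emph{form} is a list $p\in[m]^h$, and $p(c)=\sum_{i\in p}c_i$.

\begin{corollary}[Certificate]\label{cor:cert}
There is an absolute constant $K_*$ such that the following holds. Let
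$\Ff$ be a list of $P\ge m$ forms of length $h\ge2$, in which each
$i\in[m]$ occurs at most $2hP/m$ times. One can build a system $S$ with
$|S|\le h^{O(1)}P$, and a set $U=\{s_p:p\in\Ff\}$ of its variables, such
that
\begin{enumerate}[(i)]
\item there is a linear bijection $c\mapsto x(c)$ from $L$ to the
  solutions of $S$, in which $s_p$ takes the value $p(c)$, and
\item $(S,U)$ is $(K_*,\eta)$-sound with $\eta=2^{-O(\log^2h)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Start with variables $z_1,\dots,z_m$. For each form, add a \emph{chain} of
$h$ variables and $h$ constraints that compute its partial sums, and let
$s_p$ be the last variable. For each check of $L$, add a chain computing
its sum and a constraint that the sum is zero. Repeat the constraints of
the check chains $\lceil hP/m\rceil$ times. The resulting system $S_0$
has size $\Theta(hP)$ and satisfies (i).

Suppose $\rej_{S_0}(f)=r$. Then $O(rm)$ check chains contain a violated
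constraint. So the values of the $z_i$ violate $O(rm)$ checks, and differ
from some $c\in L$ in $O(rm)$ places. A chain agrees with $x(c)$ unless it
contains a violated constraint or reads one of these places. This happens
for $O(rm)$ check chains and $O(rhP)$ form chains. Hence $\Delta_U$ and
$d_{S_0}$ between $f$ and $x(c)$ are both $O(hr)$. That is, $(S_0,U)$ is
$(K_0,1)$-sound with $K_0=O(h)$.

Apply Lemma~\ref{lem:amp} a total of $\lceil\log_2K_0\rceil=O(\log h)$
times. The first parameter falls to at most $K_*=2A+1$, and the size
grows by a factor $h^{O(1)}$. In every round $\omega\le h^{O(1)}$, so the
second parameter ends at $2^{-O(\log^2h)}$.
\end{proof}

\section{Local Testing Near the GV Bound}

Keep the notation of Corollary~\ref{cor:cert}. Given a list $\mathcal W$ of
$N_0$ tuples, each consisting of $k\ge2$ forms of $\Ff$, encode $c\in L$ by
\[
\Bigl(\ \bigl(p_1(c)+\dots+p_k(c)\bigr)_{(p_1,\dots,p_k)\in\mathcal W}\ ,\
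x(c)\ \Bigr).
\]
We call the two parts the \emph{main part} and the \emph{certificate}. The
certificate has at most $3|S|$ positions.

\begin{lemma}[Assembly]\label{lem:assembly}
Suppose that no form occurs more than $BN_0/P$ times in $\mathcal W$, where
$B\ge1$, and that $3|S|\le\eta N_0$. Then this code is locally testable
with $k+1$ queries and soundness $1/(2+2BK_*)$.
\end{lemma}

\begin{proof}
With probability $1/2$, test a random constraint of $S$. Otherwise choose
a random tuple, and test that its position equals
$s_{p_1}+\dots+s_{p_k}$. Suppose $f$ is rejected with probability $r$.
There is a $c\in L$ with $\Delta_U+\eta\,d_S\le2K_*r$, where the distances
are between the certificate of $f$ and $x(c)$.

A wrong position of the main part either fails its test or has a form
whose variable is wrong. So there are at most $(2r+B\Delta_U)N_0$ of them.
The certificate has at most $3|S|\,d_S\le\eta\,d_SN_0$ wrong positions.
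The distance from $f$ to the encoding of $c$ is thus at most
$2r+2BK_*r$.
\end{proof}

In both proofs below, $\Ff$ is the set $W_\ell$ of walks of some length
$\ell=O(\log(1/\eps))$ in the graph of Lemma~\ref{lem:walk}. The edges of
a random walk are uniform and the graph is even, so
Corollary~\ref{cor:cert} applies, with $P=|V|d^\ell$ and
$h=\ell h_0=O(\log^2(1/\eps))$. For small $\eps$ we have $\eta\ge\eps$,
and the factor $h^{O(1)}$ is smaller than $\eps^{-\beta}$.

\subsection{Explicit Codes}

\begin{proof}[Proof of Theorem~\ref{thm:ltc}]
Let $\ell$ be least with $d^{-(1-2\beta)\ell}\le\eps/2$. Let $\mathcal W$
list the walks in $W_{2\ell}$, each written as the pair of its halves.
Then $N_0=Pd^\ell$, and every form occurs exactly $2N_0/P$ times. Since
$d^{-\ell}\le(\eps/2)^{1+2\beta}$,
\[
3|S|/N_0\le h^{O(1)}d^{-\ell}\le\eps/2\le\eta .
\]
Lemma~\ref{lem:assembly} gives a $3$-query test with soundness
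$1/(2+4K_*)$.

For $c\ne0$, the main part has bias at most $\eps/2$ by
Lemma~\ref{lem:walk}. The certificate is at most an $\eps/2$ fraction of
the positions, so the code is $\eps$-balanced. Its length is at most
$2|V|d^{2\ell}\le m\cdot\eps^{-2-O(\beta)}$, and its dimension is at least
$r_0m$.
\end{proof}

\subsection{Meeting the GV Bound}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
Let $\ell$ be least with $d^{-(1/2-\beta)\ell}\le\eps^{0.4}$. For small
$\eps$, both $P$ and $3|S|$ are at most $m\eps^{-0.85}$. Let $n=\dim L$,
and take $m$ large enough that $n\ge1/\eps$. Sample
\[
N_1=\Bigl\lceil\frac{2\ln2\cdot(n+3)}{(\eps-\eps^{1.1})^2}\Bigr\rceil
\]
independent uniform triples of forms.

For $c\neq0$, the sign of a random triple has mean at most $\eps^{1.2}$
in absolute value. By Hoeffding's inequality, the empirical mean deviates
from it by more than $\eps-\eps^{1.1}$ with probability at most
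$2^{-n-2}$. So with probability at least $3/4$, all nonzero $c$ have bias
at most $\eps-\eps^{1.1}+\eps^{1.2}$ on the sampled triples.

Each form occurs $\mu=3N_1/P\ge1/\eps$ times in expectation. Delete every
triple containing a form that occurs more than $2\mu+1$ times. By the
Chernoff bound, a given triple is deleted with probability at most
$3e^{-\mu/3}\le3\eps^3$. So with probability at least $3/4$, at most
$12\eps^3N_1$ triples are deleted.

Fix an outcome in which both events hold, and let $\mathcal W$ list the
$N_0$ remaining triples. No form occurs more than $3\mu\le18N_0/P$ times,
and $3|S|=O(\eps^{1.15})N_0\le\eta N_0$. Lemma~\ref{lem:assembly} gives a
$4$-query test with soundness $1/(2+36K_*)$. The deletions and the
certificate change the bias by $O(\eps^{1.15})$, so the code is
$\eps$-balanced for small $\eps$. Its length is at most
$(1+O(\eps^{1.15}))N_1$, so its rate is
$(1-O(\eps^{0.1}))\cdot\eps^2/(2\ln2)$.
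\end{proof}

\end{document}
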